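# A sharp Gaussian volume inequality for Ricci flow and the volume growth of steady Ricci solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete steady gradient Ricci soliton has at most Euclidean volume growth, with no assumption on its curvature or potential. The best general bound was $e^{C\sqrt r}$. The result follows from a sharp volume inequality for arbitrary complete Ricci flows. On an ancient flow it states that $\int(4\pi a)^{-n/2}e^{-d^2/4a}\,dV\le 1$, with equality only on $\mathbb R^n$. We also prove, with the optimal constant, the logarithmic estimate for the potential proposed by Wei and Wu.

## 1. Introduction

Manifolds are connected and have dimension $n\ge2$. We write $R$ for scalar curvature and $\omega_n$ for the volume of the Euclidean unit ball. A Ricci flow is *complete* if each time slice is complete. No bound on the curvature tensor is assumed anywhere.

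A steady gradient Ricci soliton is a complete $(M^n,g,f)$ with $\operatorname{Ric}+\nabla^2f=0$. It has $R\ge0$ and generates a complete ancient Ricci flow [Ch, Zz]. By Hamilton's identity, $R+|\nabla f|^2$ is a constant $\Lambda$.

### Previous results

Shrinking solitons have at most Euclidean volume growth [CaZ]. For steady solitons the following upper bounds were known; see the survey [CMZ].

* In general, $\operatorname{Vol}B(p,r)\le Ce^{C\sqrt r}$. This is due to Munteanu and Sesum [MS], who noted that they knew no example with faster than polynomial growth.
* Wei and Wu [WW] proved $\operatorname{Vol}B(p,r)\le Cr^n$ under a uniformity condition on $f$.
* Chan, Ma and Zhang [CMZ] proved polynomial growth when $f$ is proper and $R=O(1/r)$.
* Bamler, Chan, Ma and Zhang [BCMZ] proved the bound $Cr^n$ for solitons with bounded Nash entropy that have bounded curvature or are singularity models.

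The last result uses Bamler's non-inflating theorem [Ba, Theorem 8.1], which followed earlier work such as [Zq]. That theorem bounds volume ratios in terms of the Nash entropy, with a non-sharp constant. Recently Huang and Peng [HP1, HP2] extended entropy monotonicity and pseudolocality to complete flows of unbounded curvature.

### New results

For a complete manifold $(M,g)$ put
$$\Theta_g(p,a)=\int_M(4\pi a)^{-n/2}e^{-d(p,x)^2/4a}\,dV(x).$$
Gaussian volume functionals of this kind are also studied in [FHS]. We use backward time $\tau$, so that $g(0)$ is the final slice of the flow.

**Theorem A.** *Let $g(\tau)$, $\tau\in[0,T]$, be a complete solution of $\partial_\tau g=2\operatorname{Ric}$ with $R\ge\kappa$ for some $\kappa\in\mathbb R$. Then for all $p\in M$ and $0<a\le4T$,*
$$\Theta_{g(0)}(p,a)\le e^{-\kappa a/3}.$$
*If $\kappa=0$ and equality holds for one pair $(p,a)$, then $(M,g(0))$ is Euclidean space.*

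The coefficient $1/3$ is optimal, since $\Theta_g(p,a)=1-R(p)a/3+o(a)$ as $a\to0$ on a closed manifold. To my knowledge, Theorem A is new even for closed flows.

**Theorem B.** *Let $(M^n,g)$ be a complete steady gradient Ricci soliton, or more generally a time slice of any complete ancient Ricci flow. Let $p\in M$.*

1. *For all $a>0$ we have $\Theta_g(p,a)\le1$. The inequality is strict unless $(M,g)$ is Euclidean space.*
2. *For all $r>0$,*
$$\operatorname{Vol}B(p,r)\le\Big(\frac{2\pi e}{n}\Big)^{n/2}r^n\le\sqrt{\pi(n+1)}\;\omega_nr^n .$$
3. *$\liminf_{r\to\infty}\operatorname{Vol}B(p,r)/(\omega_nr^n)\le1$.*
4. *Every finitely generated subgroup of $\pi_1(M)$ has polynomial growth of degree at most $n$, and so is virtually nilpotent.*

The exponent $n$ in (2) is optimal. I do not know whether the factor $\sqrt{\pi(n+1)}$ can be replaced by $1$.

For $\Lambda=1$, Wu [Wu] and Munteanu–Sesum [MS] proved $\min_{\partial B(p,r)}f=-r+O(\sqrt r)$. Wei and Wu [WW] improved the error to $O(\log r)$ under an extra hypothesis, and suspected that this always holds. It does.

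**Theorem C.** *On a complete steady gradient Ricci soliton with $R+|\nabla f|^2=1$, for all $p$ and $r>0$,*
$$-r\le\min_{\partial B(p,r)}f-f(p)\le-r+\frac{n-1}{4}\log(1+r)+C(n).$$
*The coefficient $(n-1)/4$ is optimal for every $n\ge3$.*

### The method

The proof of Theorem A has a parallel in Wu's argument [Wu], which uses the Wei–Wylie comparison [WWy] along a minimal geodesic $\gamma$:
$$\Delta_fr\le\frac{n-1}r+\frac2{r^2}\int_0^r\big(f(\gamma(t))-f(\gamma(r))\big)\,dt,\qquad\Delta_f=\Delta-\nabla f\cdot\nabla. \tag{1}$$
Wu's idea is to keep the last term instead of replacing it by its worst case. After integration he balances it against an exact identity, $\Delta_ff=-\Lambda$.

Up to a factor, that term is the derivative at $\tau=0$ of a deformation $D(\cdot,\tau)$ of $r^2$, namely Perelman's function $\bar L$ (Remark 6). We keep the term for every $\tau$ and balance it against the Hamilton–Jacobi identity for $D$. The cancellation is exact along the paths $\tau(s)=s(1-s/a)$. These paths go into the past and then *return to the final slice*, where $D$ is again the squared distance. Theorem C comes from a heat flow version of Wu's balance.

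## 2. Curves of bounded action cannot escape

This section is needed only because the curvature may be unbounded. Here we use forward time: $g_t$, $t\in[0,T]$, is a complete Ricci flow with $R\ge-K$, where $K\ge0$. Write $\Box=\partial_t-\Delta$ and fix $p\in M$.

The function $d_t(p,x)$ is continuous and proper on $M\times[0,T]$. Indeed, for $t$ near $t_0$ the metrics are uniformly close on the compact closure of $B_{t_0}(p,2r)$, so this ball contains $B_t(p,r)$.

In particular $\operatorname{Ric}$ is bounded on $\{d_t(p,\cdot)\le1\}$. By [Pe, Lemma 8.3(a)] there is therefore $C_0\geq 0$ such that $\rho=d_t(p,\cdot)+C_0t$ satisfies $\Box\rho\ge0$, in the barrier sense, wherever $d_t(p,\cdot)>1$.

Fix a smooth nonincreasing function $\eta$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. For $r>1+C_0T$, the function $\phi_r=\eta(\rho/r)$ has compact support and satisfies
$$\phi_r(p,t)=1,\qquad|\nabla\phi_r|\le C/r,\qquad\Box\phi_r\le C/r^2. \tag{2}$$
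By Calabi's trick we may treat $\phi_r$ as smooth in maximum principle arguments. The first lemma is Chen's localization argument [Ch].

**Lemma 1.** *Let $u$ be smooth on $M\times[t_1,T]$ and let $b>0$. Suppose that $\Box u\le-bu^2$ wherever $u>0$. Then $u\le\sup u_+(\cdot,t_1)$ and $u\le1/(b(t-t_1))$.*

*Proof.* Let $\theta(t)$ be $1$ or $t-t_1$. At a positive maximum of $\theta\phi_r^2u$ with $t>t_1$, we have $\nabla u=-2u\nabla\phi_r/\phi_r$. By (2),
$$0\le\Box(\theta\phi_r^2u)\le\theta'\phi_r^2u-b\theta\phi_r^2u^2+C\theta u/r^2 .$$
Thus $b\theta\phi_r^2u\le\theta'+C\theta/r^2$ at that point. Let $r\to\infty$. ∎

The next lemma is a variant of estimates in [BZ] and [HP2, Lemma 3.1]. The gradient argument is taken from the latter.

**Lemma 2.** *Let $h$ be a bounded smooth solution of $\Box h=0$ on $M\times[t_1,T]$, with $|\nabla h|\le\ell$ at time $t_1$. Then*
$$|\nabla h|\le\ell,\qquad|\partial_th|\le\ell\Big(2R+\frac{2n}{t-t_1}\Big)^{1/2}.$$

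*Proof.* We use the standard identities
$$\Box|\nabla h|^2=-2|\nabla^2h|^2,\qquad\Box\Delta h=2\langle\operatorname{Ric},\nabla^2h\rangle,\qquad\Box R=2|\operatorname{Ric}|^2 .$$
For $N>\sup h^2$, the function $u=|\nabla h|^2/(N-h^2)$ satisfies
$$\Box u=-2u^2-\frac2{N-h^2}\Big|\nabla^2h+\frac{2h\,dh\otimes dh}{N-h^2}\Big|^2 .$$
Applying Lemma 1 and letting $N\to\infty$ gives $|\nabla h|\le\ell$.

For $\mu\in\mathbb R$ put $Q=2R+2\mu\Delta h-\mu^2|\nabla h|^2$. Then
$$\Box Q=2|\operatorname{Ric}|^2+2|\operatorname{Ric}+\mu\nabla^2h|^2\ge\frac1{2n}\big(Q+\mu^2|\nabla h|^2\big)^2 .$$
So Lemma 1 applies to $-Q-\mu^2\ell^2$ with $b=1/(2n)$. It gives
$$\mu^2\ell^2+2\mu\Delta h+2R+\frac{2n}{t-t_1}\ge0\qquad\text{for all }\mu .$$
The discriminant is nonpositive, which is the second estimate. ∎

**Proposition 3.** *For each $A>0$ there is a compact subset of $M$ containing every absolutely continuous curve $\gamma:[t_1,T]\to M$, $0\le t_1<T$, that satisfies*
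$$\gamma(T)=p,\qquad\int_{t_1}^T\Big(|\gamma'|_{g_t}+\sqrt{R+K}\Big)dt\le A .$$

*Proof.* The hypothesis passes to final subarcs, so it suffices to bound $\rho(\gamma(t_1),t_1)$. Suppose this number is at least $2r$, where $r>1+C_0T$.

Choose $0\le h_1\in C_c^\infty(M)$ with $|h_1-\phi_r(\cdot,t_1)|\le1/4$ and $|\nabla h_1|_{g_{t_1}}\le2C/r$. Dirichlet exhaustion gives a bounded smooth solution $h\ge0$ of $\Box h=0$ with $h(\cdot,t_1)=h_1$. By (2) and the maximum principle on the support of $\phi_r$,
$$h\ge\phi_r-\tfrac14-CT/r^2 .$$
Also $h(\gamma(t_1),t_1)\le1/4$. Integrating Lemma 2 along $\gamma$, we get
$$\frac12-\frac{CT}{r^2}\le h(p,T)-h(\gamma(t_1),t_1)\le\frac{2C}r\Big(\sqrt2A+2\sqrt{2nT}\Big).$$
This bounds $r$ independently of $\gamma$ and $t_1$. ∎

## 3. The deformed squared distance

Return to the setting of Theorem A. Put $K=\max(0,-\kappa)$ and $d_0=d_{g(0)}(p,\cdot)$. For an $H^1$ curve $c:[0,1]\to M$ with $c(0)=p$, and for $\tau\in[0,T]$, define
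$$\mathcal A_\tau(c)=\int_0^1\Big(|c'(\lambda)|^2_{g(\tau\lambda^2)}+4\tau^2\lambda^2R(c(\lambda),\tau\lambda^2)\Big)d\lambda,\qquad D(x,\tau)=\inf_{c(1)=x}\mathcal A_\tau(c).$$
Then $D(\cdot,0)=d_0^2$. For $\tau>0$, the function $D/4\tau$ is Perelman's reduced distance [Pe, §7].

**Lemma 4.** *The infimum is attained by a smooth curve. The function $D$ is locally Lipschitz and locally semiconcave on $M\times[0,T]$, and its sublevel sets are compact. For some constant $C$,*
$$D\ge e^{-C\tau}d_0^2-C\tau^2\quad\text{on }\{D\le1\}. \tag{3}$$

*Proof.* If $\mathcal A_\tau(c)\le A$, then Cauchy–Schwarz gives
$$\int_0^1\big(|c'|+2\tau\lambda\sqrt{R+K}\big)d\lambda\le\sqrt2\,\big(A+\tfrac43KT^2\big)^{1/2}.$$
In the variable $t=T-\tau\lambda^2$, the left side is the integral in Proposition 3. So, for fixed $A$, all such curves lie in one compact set. For $\tau=0$ this follows from completeness.

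On that compact set $e^{-C\tau}g(0)\le g(\tau\lambda^2)\le e^{C\tau}g(0)$. This gives (3). It also gives minimizers by the direct method, and these are smooth by the Euler–Lagrange equation.

Let $c$ be a minimizer for $(x,\tau)$. For small $v\in T_xM$, let $v(\lambda)$ be its parallel extension along $c$ and put $c_v(\lambda)=\exp_{c(\lambda)}(\lambda v(\lambda))$, both with respect to $g(0)$. Then
$$D(\exp_xv,\tau')\le\mathcal A_{\tau'}(c_v),$$
with equality at $(v,\tau')=(0,\tau)$. For $x$ in a compact set, the minimizers have bounded energy and stay in a compact set. So the right side is uniformly bounded in $C^2$ as a function of $(v,\tau')$. Hence $D$ is locally Lipschitz and semiconcave. Its sublevel sets are closed, and therefore compact. ∎

Thus the existence of minimizers, which is part of the "$\mathcal L$-completeness" hypothesis of [ChZ], is automatic here. The next two relations are Perelman's. We include a proof to show that no global bounds are used.

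**Lemma 5.** *Almost everywhere on $M\times(0,T)$,*
$$\partial_\tau D+\Delta D\le2n, \tag{4}$$
$$8\tau\,\partial_\tau D+|\nabla D|^2=4D+16\tau^2R. \tag{5}$$

*Proof.* By Alexandrov's theorem we may assume that $D$ has a second order expansion at $(x,\tau)$. Let $c$ be a minimizer. The first variation formula gives $\nabla D=2c'(1)$. Initial subarcs of $c$ also minimize, so for $0<\mu\le1$,
$$D(c(\mu),\tau\mu^2)=\mu\int_0^\mu\big(|c'|^2+4\tau^2\lambda^2R\big)d\lambda .$$
Differentiating at $\mu=1$ gives (5).

For (4), all geometric quantities at $c(\lambda)$ refer to $g(\tau\lambda^2)$. Take an orthonormal frame $E_i$ at $x$ and extend it along $c$ by $\nabla_{c'}E_i=-2\tau\lambda\operatorname{Ric}(E_i)$. It stays orthonormal. Put
$$c_v(\lambda)=\exp^{g(\tau\lambda^2)}_{c(\lambda)}\Big(\lambda\sum_iv_iE_i\Big),\qquad U(v,\tau')=\mathcal A_{\tau'}(c_v).$$
In normal coordinates at $x$, the function $U$ touches $D$ from above at $(0,\tau)$. Hence $\partial_\tau D=\partial_{\tau'}U$ and $\Delta D\le\Delta_vU$ there.

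In the second variation, the dependence of the connection on $\lambda$ contributes $-2\lambda^2\sum_i\langle(\partial_\lambda\Gamma)(E_i,E_i),c'\rangle$. This vanishes by the contracted Bianchi identity. Since $\nabla_{c'}(\lambda E_i)=E_i-2\tau\lambda^2\operatorname{Ric}(E_i)$, we obtain
$$\Delta_vU=\int_0^1\Big(2n-8\tau\lambda^2R+8\tau^2\lambda^4|\operatorname{Ric}|^2-2\lambda^2\operatorname{Ric}(c',c')+4\tau^2\lambda^4\Delta R\Big)d\lambda .$$
Direct differentiation gives
$$\partial_{\tau'}U=\int_0^1\Big(2\lambda^2\operatorname{Ric}(c',c')+8\tau\lambda^2R+4\tau^2\lambda^4\partial_\tau R\Big)d\lambda .$$
The sum is $2n$, because $\partial_\tau R=-\Delta R-2|\operatorname{Ric}|^2$. ∎

**Remark 6.** On a steady soliton, $g(\tau)=\Phi_\tau^*g$, where $\Phi_\tau$ is the flow of $-\nabla f$. Substitute $\sigma(\lambda)=\Phi_{\tau\lambda^2}(c(\lambda))$, as in [BCMZ], and integrate by parts. In the fixed metric $g$, the function $D$ becomes
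$$D(x,\tau)=\inf_\sigma\int_0^1\Big(|\sigma'|^2+4\tau\big(f(x)-f(\sigma)\big)\Big)d\lambda+\tfrac43\Lambda\tau^2 ,$$
and (4) becomes $\Delta_fD\le2n-\partial_\tau D$. At $\tau=0$ this is exactly (1).

## 4. Proofs of Theorems A and B

### Proof of Theorem A

Fix $0<a\le4T$. For $s\in(0,a]$ set
$$\alpha=\frac sa,\qquad\tau(s)=s(1-\alpha)\in[0,T],\qquad w(x,s)=(4\pi s)^{-n/2}\exp\Big(-\frac{D(x,\tau(s))}{4s}\Big).$$
Below, $\nabla$, $\Delta$, $R$ and $dV$ refer to $g(\tau(s))$. We have
$$\frac{d\tau}{ds}=1-2\alpha=\frac{2\tau}s-1,\qquad\partial_s\,dV=(1-2\alpha)R\,dV. \tag{6}$$
Since $\tau(a)=0$, we also have $\int w(\cdot,a)\,dV=\Theta_{g(0)}(p,a)$.

The function $w$ is modelled on the Cheeger–Yau subsolution [CY]. The formal case $a=\infty$ is Perelman's reduced volume density.

**Step 1: a differential inequality.** Almost everywhere,
$$\begin{aligned}
\frac{4s}w(\partial_s-\Delta)w&=-2n+\Delta D-\frac{d\tau}{ds}\,\partial_\tau D+\frac{4D-|\nabla D|^2}{4s}\\
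&=-2n+\Delta D+\Big(\frac{2\tau}s-\frac{d\tau}{ds}\Big)\partial_\tau D-\frac{4\tau^2}sR ,
\end{aligned}$$
where the second line uses (5). By (6), the coefficient of $\partial_\tau D$ is $1$. So (4) yields
$$(\partial_s-\Delta)w\le-(1-\alpha)^2Rw. \tag{7}$$

**Step 2: integration.** We do not yet know that $w$ is integrable, so we truncate. For $\varepsilon>0$ put
$$z=(w-\varepsilon e^{Ks})_+,\qquad m_\varepsilon(s)=\int_Mz\,dV .$$
By Lemma 4, on each $M\times[s_0,a]$ with $s_0>0$, the function $z$ is Lipschitz, compactly supported, and semiconvex in $x$. In particular $m_\varepsilon$ is locally Lipschitz on $(0,a]$.

We claim that almost everywhere
$$\partial_sz\le\Delta z-(1-\alpha)^2Rz, \tag{8}$$
where $\Delta z$ is the pointwise Laplacian. On $\{z>0\}$ this follows from (7) and $-(1-\alpha)^2R\le K$. Points of $\{z=0\}$ are minima of $z$, so $\partial_sz=0\le\Delta z$ at almost all of them.

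The distributional Laplacian of $z(\cdot,s)$ is a measure of total mass zero. Its singular part is nonnegative by semiconvexity. Hence $\int\Delta z\,dV\le0$. Since $(1-2\alpha)-(1-\alpha)^2=-\alpha^2$, equations (6) and (8) give, for almost every $s$,
$$m_\varepsilon'(s)\le-\frac{s^2}{a^2}\int_MRz\,dV\le-\kappa\,\frac{s^2}{a^2}\,m_\varepsilon(s). \tag{9}$$

**Step 3: the limit $s\to0$.** On the support of $z(\cdot,s)$,
$$D\le4s\log\big(\varepsilon^{-1}(4\pi s)^{-n/2}\big),$$
and the right side tends to $0$. By (3), the support shrinks to $p$. On it we have
$$z\,dV\le(1+o(1))\,(4\pi s)^{-n/2}\exp\big(-e^{-Cs}d_0^2/4s\big)\,dV_{g(0)} .$$
Integrating in normal coordinates at $p$ gives $\limsup_{s\to0}m_\varepsilon(s)\le1$.

Now (9) implies $m_\varepsilon(a)\le e^{-\kappa a/3}$. Letting $\varepsilon\downarrow0$ proves the inequality, by monotone convergence.

**Step 4: equality.** Let $\kappa=0$. Integrating the first inequality in (9) and letting $\varepsilon\downarrow0$ gives
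$$\Theta_{g(0)}(p,a)+\int_0^a\frac{s^2}{a^2}\int_MRw\,dV\,ds\le1 .$$
If $\Theta_{g(0)}(p,a)=1$, then $R\equiv0$ on $M\times[0,a/4]$, since $w>0$. The evolution equation of $R$ then gives $\operatorname{Ric}\equiv0$ there.

On any complete manifold, the layer cake formula gives
$$\Theta_g(p,a)=\int_0^\infty\frac{\operatorname{Vol}B(p,2\sqrt{ay})}{\omega_n(2\sqrt{ay})^n}\;\frac{y^{n/2}e^{-y}}{\Gamma(\frac n2+1)}\,dy. \tag{10}$$
This is an average of volume ratios. For our Ricci-flat metric each ratio is at most $1$ by Bishop's theorem, so all of them equal $1$. The equality case of Bishop's theorem shows that $(M,g(0))$ is $\mathbb R^n$. ∎

### Proof of Theorem B

Complete ancient flows have $R\ge0$ [Ch, Corollary 2.5]. So Theorem A applies with $\kappa=0$ and every $T$, which proves (1).

By (1), $\operatorname{Vol}B(p,r)\le(4\pi a)^{n/2}e^{r^2/4a}$. Taking $a=r^2/2n$ gives the first bound in (2). The second follows from Stirling's inequality:
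$$\omega_n^{-1}(2\pi e/n)^{n/2}=(2e/n)^{n/2}\,\Gamma(\tfrac n2+1)\le\sqrt{\pi n}\,e^{1/(6n)}\le\sqrt{\pi(n+1)} .$$

Part (3) follows from (10) and Fatou's lemma as $a\to\infty$.

For (4), apply (2) to the universal cover and use Milnor's packing argument [Mi]. The translates of a small ball by the group elements of word length at most $k$ are disjoint, and they lie in a ball of radius $Ck$. So there are $O(k^n)$ such elements. Finitely generated groups of polynomial growth are virtually nilpotent [Gr]. ∎

## 5. Proof of Theorem C

Put $F=f(p)-f$, $d=d(p,\cdot)$, $L=\Delta_f$ and $dm=e^FdV$. Then
$$LF=1,\qquad|\nabla F|^2=1-R\le1 .$$
The first identity shows that $M$ is noncompact. The second gives $|F|\le d$, and hence the lower bound in the theorem. In this section $C$ depends only on $n$.

Choose $0\le u_0\in C_c^\infty(B(p,1))$ with $\int u_0\,dm=1$, and let $u=e^{tL}u_0$. Since $M$ is complete and $\operatorname{Ric}+\nabla^2f=0$, the following facts are standard [BGL, §3.2]:

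* $u>0$ for $t>0$, and $\int u\,dm=1$;
* $u$ and $|\nabla u|$ are bounded;
* $u$, $\nabla u$, $Lu$ and $\nabla^2u$ are bounded in $L^2(m)$, the last by the integrated Bochner formula.

Write
$$\mathbb E[\varphi]=\int\varphi\,u\,dm,\qquad V=-\nabla\log u,\qquad I(t)=\mathbb E|V|^2 .$$
All integrations by parts below use cutoffs $\chi_k\uparrow1$ with $|\nabla\chi_k|\le1/k$. The errors tend to zero because the vector fields involved lie in $L^1(m)$.

**Step 1: $I(t)\le1+n/(2t)$.** This is a static form of Perelman's bound for the $\mathcal F$-functional [Pe].

Let $v=u+\varepsilon$ and $I_\varepsilon=\int|\nabla v|^2/v\,dm$. Bochner's formula gives
$$(\partial_t-L)\frac{|\nabla v|^2}v=-2v|\nabla^2\log v|^2 .$$
The gradient of $|\nabla v|^2/v$ is bounded in $L^1(m)$. Hence $I_\varepsilon$ is locally absolutely continuous, and
$$I_\varepsilon'=-2\int v|\nabla^2\log v|^2dm\le-\frac2n\big(\mathbb E[\Delta\log v]\big)^2 .$$
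Let $G=u-\varepsilon\log(1+u/\varepsilon)$. Then $0\le G\le u$ and $\nabla G=u\nabla\log v$. Using $LF=1$, we get
$$\mathbb E[\Delta\log v]=\int uL\log v\,dm-\int\langle\nabla F,\nabla G\rangle\,dm=-I_\varepsilon+\int G\,dm\le1-I_\varepsilon .$$
So $I_\varepsilon'\le-\frac2n(I_\varepsilon-1)_+^2$, which implies $I_\varepsilon\le1+n/(2t)$. Let $\varepsilon\downarrow0$.

**Step 2: moments.** Since $\sqrt I$ is integrable near $t=0$, every bounded Lipschitz function $\varphi$ satisfies
$$\frac d{dt}\mathbb E[\varphi]=\mathbb E\langle V,\nabla\varphi\rangle \tag{11}$$
in the integrated sense. Taking $\varphi=\min(d,k)^2$ and using Cauchy–Schwarz gives $(\mathbb E[d^2])^{1/2}\le1+\int_0^t\sqrt I$. So (11) extends to locally Lipschitz functions whose gradient is $O(1+d)$.

For Lipschitz, piecewise smooth $\psi:\mathbb R\to\mathbb R$, integration by parts and $LF=1$ give
$$\mathbb E\big[\psi(F)\langle V,\nabla F\rangle\big]=\mathbb E\big[\psi(F)+\psi'(F)|\nabla F|^2\big]. \tag{12}$$
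In particular $\mathbb E\langle V,\nabla F\rangle=1$. Hence $\mathbb E[F]=t+c_0$ with $|c_0|\le1$.

Put $Z=F-t-c_0$. By (11) and (12), $\frac d{dt}\mathbb E[Z^2]=2\,\mathbb E|\nabla F|^2\le2$. Also $0\le\mathbb E|V-\nabla F|^2=I-1-\mathbb E[R]$. Thus
$$\mathbb E[Z^2]\le1+2t,\qquad\mathbb E[R]\le\frac n{2t}. \tag{13}$$

**Step 3: the mean of $d-F$.** Let $Y=|V|-\langle V,\nabla F\rangle\ge0$. By (11),
$$\frac d{dt}\mathbb E[d-F]\le\mathbb E[Y].$$
For $t\le16$ we use $\mathbb E[Y]\le\sqrt I-1\le\sqrt{n/(2t)}$. For $t\ge16$ introduce the weight
$$W=1+\max\Big(\frac Z{2t},\,-t^{-1/4}\Big)\ge1-t^{-1/4}\ge\frac12 .$$
By (13) and Chebyshev's inequality, the set $\{Z\le-2t^{3/4}\}$ has probability at most $t^{-1/2}$. So (12) and (13) give
$$\mathbb E\big[W\langle V,\nabla F\rangle\big]\ge\mathbb E[W]+\frac1{2t}\Big(1-t^{-1/2}-\frac n{2t}\Big).$$
On the other hand, $W|V|\le\frac12(|V|^2+W^2)$ and $|W-1|\le|Z|/(2t)$. Therefore
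$$\mathbb E\big[W|V|\big]\le\mathbb E[W]+\frac{I-1}2+\frac{\mathbb E[(W-1)^2]}2\le\mathbb E[W]+\frac{n+1}{4t}+\frac1{8t^2}.$$
Subtracting and using the lower bound for $W$, we obtain
$$\mathbb E[Y]\le\frac{n-1}{4t}+Ct^{-5/4}.$$
Since $\mathbb E[d-F]\le2$ at $t=0$, integration yields
$$\mathbb E[d-F]\le\frac{n-1}4\log(1+t)+C. \tag{14}$$

**Step 4: conclusion.** The function $d-F$ is nonnegative, and it is nondecreasing along minimal geodesics from $p$. So on $\{d\ge r\}$ it is at least
$$\delta(r):=\min_{\partial B(p,r)}(d-F)=r+\min_{\partial B(p,r)}f-f(p).$$
For $r\ge10$ take $t=2r+1$. On $\{d<r\}$ we have $Z<-r$, so by (13) this set has probability at most $5/r$. Then (14) gives
$$\Big(1-\frac5r\Big)\delta(r)\le\frac{n-1}4\log(2r+2)+C .$$
Hence $\delta(r)\le\frac{n-1}4\log(1+r)+C$. For $r\le10$ use $\delta(r)\le2r$.

Finally, on the Bryant soliton in dimension $n\ge3$ one has $rR\to(n-1)/2$, where $r$ is the distance from the tip (see [Br]). There $\partial_rf=-\sqrt{1-R}$, so
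$$f=-r+\Big(\frac{n-1}4+o(1)\Big)\log r .$$
The coefficient is therefore optimal. ∎
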